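\documentclass{amsart}

\usepackage{amsmath, amssymb, hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\gr}{gr}
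\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}    {Theorem}[subsection]
\newtheorem{corollary}  [theorem]{Corollary}
\newtheorem{lemma}      [theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}    [theorem]{Remark}

\title[Non-vanishing twists of algebraic automorphic forms]{Non-vanishing twists of almost all algebraic automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G \supset H$ be definite unitary or special orthogonal groups in $m+1$ and $m$ variables over a totally real field, with $m$ arbitrary. We order the automorphic representations of fixed level on either group by weight. We show that, outside a set of arbitrarily small density, each of them has non-zero central Rankin--Selberg $L$-value against a positive proportion of the representations of the other group. The bounds are polynomial in the density of the exceptional set, and they imply simultaneous non-vanishing along chains of groups. The proof is $p$-adic and needs no hypothesis on slopes. It rests on a description of the principal symbols of Hecke operators, viewed as matrices over a non-commutative Iwasawa algebra.
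\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

One of the chief reasons for putting automorphic forms into $p$-adic families is to prove that their $L$-values are usually non-zero. For groups compact at infinity such families are constructed in \cite{loeffler}. However, an affinoid piece of an eigenvariety contains a bounded number of forms of each weight, while the total number of forms grows polynomially with the weight. So it says nothing about a typical form. In this paper we shall work instead with the whole space of $p$-adic automorphic forms, and prove a non-vanishing theorem for typical forms on classical groups of any rank.

Let $F$ be a totally real field. Let $F'$ be either a CM quadratic extension of $F$ or $F$ itself, and let $V$ be a totally definite hermitian, respectively quadratic, space over $F'$ of dimension $m+1$. We assume $m \ge 1$ in the first case and $m \ge 3$ in the second. Fix a non-zero $e \in V$ and put $W = e^\perp$. Let $G \supset H$ be the restrictions of scalars to $\Q$ of $\U(V) \supset \U(W)$, respectively $\SO(V) \supset \SO(W)$.

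For $A \in \{G, H\}$ we write $n_A$ for the dimension of $A$ and $d_A$ for the dimension of a Borel subgroup of $A_\C$. Then
\[ n_G = d_G + d_H. \]
The weight of an automorphic representation $\pi$ of $A$ is the highest weight $\lambda$ of $\pi_\infty$, and $|\lambda|$ is its length for a fixed Weyl-invariant Euclidean norm. For a compact open $U \subset A(\A_f)$, let $\cR_A(U, X)$ be the set of automorphic representations with non-zero $U$-fixed vectors and $|\lambda| \le X$. Its cardinality has order of magnitude $X^{d_A}$ (see \S\ref{ssect:proofs}).

If $\pi$ and $\pi'$ are automorphic representations of the two groups, in either order, we write $\pi \sim \pi'$ if both have generic Arthur parameters and
\[ L(\tfrac12, \pi \times \pi') \ne 0. \]
This is the completed Rankin--Selberg $L$-function of their transfers to general linear groups over $F'$.

\begin{theorem}\label{thm:main}
Let $\{A, A'\} = \{G, H\}$, and let $U \subset A(\A_f)$ be compact open. There are a compact open $U' \subset A'(\A_f)$ and constants $c, C > 0$ with the following property. Let $X \ge 1$ and $\delta \ge C X^{-1/(2n_G)}$, and let $\cS \subseteq \cR_A(U, X)$ be any set with at least $\delta X^{d_A}$ elements. Then
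\[ \#\left\{ (\pi, \pi') \in \cS \times \cR_{A'}(U', CX) : \pi \sim \pi' \right\} \ge c\, \delta^{2 n_G} X^{d_G + d_H}. \]
\end{theorem}

The strength of the theorem lies in the set $\cS$ being arbitrary: it need not be defined by local conditions, or be visible to a trace formula. We may therefore take it to be a set of counterexamples, and obtain a statement about individual representations.

\begin{corollary}\label{cor:individual}
With the same notation, and a smaller $c$, all but at most $\delta X^{d_A}$ of the $\pi \in \cR_A(U, X)$ satisfy
\[ \#\{ \pi' \in \cR_{A'}(U', CX) : \pi \sim \pi' \} \ge c\, \delta^{2n_G - 1} X^{d_{A'}}. \]
\end{corollary}

Taking $\delta$ fixed, every $\pi$ outside a set of arbitrarily small density has a positive proportion of non-vanishing twists. Taking $\delta$ to be a small negative power of $X$, we see that for each $\epsilon > 0$ there are at least $X^{d_{A'} - \epsilon}$ such twists for $100\%$ of $\pi$, with a power saving in the number of exceptions. The corollary can also be iterated.

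\begin{corollary}\label{cor:chains}
Let $G_1 \subset G_2 \subset \dots \subset G_r$ be a chain of groups in which each consecutive pair is of the above type. For suitable levels $U_i$ and all large $X$, a positive proportion of the tuples $(\pi_1, \dots, \pi_r) \in \prod_i \cR_{G_i}(U_i, X)$ satisfy
\[ L(\tfrac12, \pi_1 \times \pi_2)\, L(\tfrac12, \pi_2 \times \pi_3) \cdots L(\tfrac12, \pi_{r-1} \times \pi_r) \ne 0. \]
\end{corollary}

One expects non-vanishing for $100\%$ of the pairs with root number $+1$. We do not prove this, nor do we eliminate the exceptional $\pi$. What we prove directly is a theorem on Gan--Gross--Prasad periods (theorem \ref{thm:periods}). The passage to $L$-values, and the existence of Galois representations in the orthogonal case, use the endoscopic classification of automorphic representations. They are subject to the same proviso on the twisted weighted fundamental lemma as the works cited in \S\ref{ssect:inputs}.

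The method is as follows. Measures on the $p$-adic tower of class sets of $A$ form a free module over a non-commutative Iwasawa algebra. A Hecke operator modulo $p$ is thus a matrix over a ring whose associated graded is the ring of polynomials on the dual of the Lie algebra. We attach to it algebraic functions of a point $\xi$ of this space, its symbols. We find $d_A$ Hecke operators whose symbols determine, up to finite ambiguity, the characteristic polynomial of the pencil $\xi + T \xi^{(p)}$, where $\xi^{(p)}$ is the image of $\xi$ under Frobenius. For $\xi \in \g^*$, the pencils attached to $\xi$ and to $\xi|_\h$ together determine $\xi$ up to finite ambiguity. So a polynomial in the Hecke operators of the two groups can suffer no cancellation in its leading term. If there were few non-zero periods, a polynomial of low degree would annihilate the period functional, and this turns out to be impossible. The algebra is carried out in \S\ref{sect:local}, and it is applied to automorphic forms in \S\ref{sect:global}.

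\subsection{Relation to other approaches}

Positive proportions of non-vanishing are usually obtained from mollified moments, as in \cite{iwaniec-sarnak} and \cite{kmv}. This requires a second moment, which is available only in small degree. For Gan--Gross--Prasad pairs of arbitrary rank, a given representation of the larger unitary group is known to have at least one non-vanishing twist (\cite{zhang}, \cite[\S 1.1.5]{bpcz}). The recent preprint \cite{stabilizer} produces arbitrarily many for definite orthogonal groups, by varying the subgroup $H$. Nelson and Venkatesh \cite{nelson-venkatesh} evaluate a first moment in any rank, and for $\U(2,1) \times \U(1,1)$ a first moment gives a small power of the level \cite{mry}.

A second tradition uses $p$-adic towers to prove non-vanishing, as in \cite{cornut-vatsal}; there the form is fixed and an abelian twist varies. Non-commutative Iwasawa algebras have been used to bound multiplicities from above in \cite{calegari-emerton} and \cite{fu}, the latter through the microlocal theory of \cite{ardakov-wadsley}.

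The work closest to ours in technique is that of Sorgdrager \cite{sorgdrager}. He bounds the dimension of Banach representations of $\GL_2$ with an infinitesimal character, by computing symbols of Casimir elements at radii close to $1$. Lemmas \ref{lemma:casimir} and \ref{lemma:lifting} and proposition \ref{prop:fibre} extend this idea to higher rank and to families. The fact that infinitesimal characters vary analytically is due to Dospinescu, Pa\v{s}k\=unas and Schraen \cite{dps}, and we use it in the form given in \cite{paskunas-quast}. The pencils of \S\ref{ssect:pencils} are a Frobenius-twisted form of the argument shift of \cite{mishchenko-fomenko}. Lemma \ref{lemma:bicone} is close to a theorem of \cite{charbonnel-moreau}, and we prove it by the method of \cite{ginzburg}. Proposition \ref{prop:separation} is a version of separation of variables \cite{sklyanin}. The use of auxiliary polynomials is borrowed from transcendence theory.

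\section{Symbols of commuting operators}
\label{sect:local}

In this section $G$ is a product of split groups $\GL_r$ and $\SO_r$, with Lie algebra $\g$, dimension $n$ and rank $\ell$. We put $d = (n + \ell)/2$ and $u = n - d$. The prime $p$ is odd and sufficiently large in terms of $G$. We identify $\g$ with $\g^*$ by the trace form.

Let $P_1, \dots, P_\ell$ be the usual basic invariants of $\g$: the non-trivial coefficients of the characteristic polynomials of the factors, with the Pfaffian in place of the determinant for even orthogonal factors. Their degrees $e_j$ satisfy $\sum e_j = d$. An element is called nilpotent if all the $P_j$ vanish on it.

\subsection{Frobenius pencils}
\label{ssect:pencils}

Let $\xi_1, \dots, \xi_n$ be linear coordinates on $\g^*$ over $\FF_p$, and put $\xi^{(p)} = (\xi_1^p, \dots, \xi_n^p)$.

\begin{definition}
The \emph{twisted invariants} of $\g$ are the polynomials $P_{j,i} \in \FF_p[\xi]$ defined by $P_j(\xi + T \xi^{(p)}) = \sum_{i=0}^{e_j} P_{j,i}(\xi)\, T^i$.
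\end{definition}

Let $Z_r$ be the variety of pairs $(x, y) \in \g \times \g$ such that $\ad x$ and $\ad y$ have rank $r$ and every linear combination of $x$ and $y$ is nilpotent.

\begin{lemma}\label{lemma:bicone}
We have $\dim Z_r \le r + u$ over $\C$, and hence in large characteristic.
\end{lemma}

\begin{proof}
Consider an irreducible locally closed $Z \subseteq Z_r$ on which $x$, $y$ and $x + y$ lie in fixed nilpotent orbits $O_1$, $O_2$ and $O_3$, with symplectic forms $\omega_i$. Since $\dim O_3 \le 2u$, it suffices to show that $Z$ is isotropic in $O_1 \times O_2 \times O_3$ for $\omega_1 + \omega_2 - \omega_3$.

Let $\mathcal{B}$ be the flag variety. Over the field $\overline{\C(Z)}(T)$ every connected reductive group is quasi-split. Applying this to a Levi factor of the Jacobson--Morozov parabolic of $x + Ty$, we see that $x + Ty$ lies in a Borel subalgebra defined over this field. As $\mathcal{B}$ is proper, after replacing $Z$ by a smooth variety \'etale over it we obtain a morphism $\beta : Z \times \PP^1 \to \mathcal{B}$ such that $ax + by$ lies in the nilradical of $\beta(x, y, [a:b])$.

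For each $(a, b) \ne 0$ this gives a map $Z \to T^*\mathcal{B}$. Let $\vartheta_{a,b}$ be the pullback of the Liouville form. Its value on a given tangent vector is a regular function of $(a, b)$, homogeneous of degree 1, and hence linear. So $\vartheta_{1,1} = \vartheta_{1,0} + \vartheta_{0,1}$. Springer fibres are isotropic \cite[\S 3.3]{chriss-ginzburg}, so on a smooth variety mapping to the preimage in $T^*\mathcal{B}$ of a single orbit, the symplectic forms of $T^*\mathcal{B}$ and of the orbit have the same pullback. Taking the exterior derivative now gives $\omega_3 = \omega_1 + \omega_2$ on $Z$. The last assertion follows from the constructibility of fibre dimension.
\end{proof}

\begin{proposition}\label{prop:nilcone}
The common zero locus of the twisted invariants has dimension at most $u$.
\end{proposition}

\begin{proof}
Stratify this locus by smooth varieties $N$ on which $\ad \xi$ has constant rank $r$. The map $(g, \xi) \mapsto (g\xi, g\xi^{(p)})$ sends $G \times N$ to $Z_r$. Frobenius has derivative zero, so the derivative of this map at $(1, \xi)$ is $(x, \eta) \mapsto ([x, \xi] + \eta, [x, \xi^{(p)}])$, which has rank at least $\dim N + r$. Hence $\dim N + r \le r + u$.
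\end{proof}

\begin{proposition}\label{prop:separation}
Suppose that $(\g, \h)$ is a product of pairs $(\mathfrak{gl}_{m+1}, \mathfrak{gl}_m)$ or $(\mathfrak{so}_{m+1}, \mathfrak{so}_m)$. Then $\FF_p(\xi)$ is algebraic over the subfield generated by the twisted invariants of $\xi \in \g^*$ and those of $\xi|_\h \in \h^*$.
\end{proposition}

\begin{proof}
We may assume there is a single factor, and we first work over $\C$. Write $x'$ for the projection of $x \in \g$ to $\h$. Let $R_j$ run over the basic invariants of $x$ and of $x'$, regarded as functions on $\g$. There are $\dim \g - \dim \h$ of them. Call $x$ good if $x$ and $x'$ are regular and the centraliser $\g_x$ meets $\h$ trivially.

We claim that the bad locus has codimension at least 2. This is standard for the two regularity conditions. An element of $\g_x \cap \h$ centralises $x'$ and kills the off-diagonal part $w$ of $x$, which lies in the standard representation of $\h$ (in the linear case, in the sum of this and its dual). If $x'$ is regular semisimple, a non-zero such element exists only if the components of $w$ in two opposite non-zero weight spaces both vanish, which is a condition of codimension 2. If $x'$ is a general point of a component of the discriminant hypersurface, then it is regular, with non-zero Pfaffian in the even orthogonal case. It therefore has a cyclic vector, and $\g_x \cap \h = 0$ for general $w$. This proves the claim.

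Hence there is a plane $\langle x, y \rangle$ all of whose non-zero elements are good. At a good point $z$, the gradients of the $R_j$ form a basis of $\g_z \oplus \h_{z'}$, by Kostant's regularity criterion. So on the projective line of this plane we have an exact sequence of vector bundles
\[ 0 \to \h \otimes \OO(-1) \xrightarrow{[\,\cdot\,, z]} \g \otimes \OO \xrightarrow{(dR_j)} \bigoplus_j \OO(\deg R_j - 1) \to 0, \]
exactness in the middle following from the ranks. The second map is then an isomorphism on global sections. This says that the coefficients of $T^i$ in $R_j(x + Ty)$, for $i < \deg R_j$, have non-zero Jacobian determinant $J(x, y)$ with respect to $x$.

For large $p$ the polynomial $J$ is non-zero modulo $p$ and has degree less than $p$, so $J(\xi, \xi^{(p)}) \ne 0$. But this is the Jacobian determinant of the corresponding $\dim \g$ twisted invariants. These are therefore algebraically independent.
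\end{proof}

\subsection{Iwasawa algebras and distributions}
\label{ssect:iwasawa}

Let $E/\Q_p$ be a finite extension, with ring of integers $\OO$, uniformiser $\varpi$ and residue field $k$. Fix $s_0 \ge 1$ and let $K$ be the kernel of $G(\Z_p) \to G(\Z/p^{s_0})$. Choose a basis $\partial_1, \dots, \partial_n$ of $\g(\Z_p)$, and put $b_i = \exp(p^{s_0}\partial_i) - 1$. These are elements of $\Lambda = \OO[[K]]$ and of $\Omega = k[[K]]$.

We filter $\Omega$ by the powers of its maximal ideal $\m$. Then $\gr \Omega = k[\g^*] = k[\xi]$, where $\xi_i = \gr b_i$; here and below, $\gr x$ is the leading term of $x$. The dimension of a finitely generated $\Omega$-module $Q$ is that of the support of $\gr Q$, so $\dim_k Q/Q\m^\nu = O(\nu^{\dim Q})$. We refer to \cite{zariskian} for the basic theory of good filtrations.

Let $\cD(K)$ be the algebra of $E$-valued locally analytic distributions on $K$. By \cite[\S 4]{schneider-teitelbaum}, its topology is defined by the multiplicative valuations
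\[ v_\theta\Bigl(\sum c_\alpha b^\alpha\Bigr) = \min_\alpha \bigl(v_p(c_\alpha) + \theta |\alpha|\bigr), \qquad \theta \in (0, 1) \cap \Q. \]
The completion $\cD_\theta$ has graded ring $k[\eps^{\pm 1}][\xi]$, where $\eps = \gr \varpi$. Let $z_j \in \cD(K)$ be an element of the centre $Z(\g)$ of the enveloping algebra, of degree $e_j$ and with top term $P_j$.

\begin{lemma}\label{lemma:casimir}
Let $\theta_r = 1/(p^r(p-1))$. Then $v_{\theta_r}(z_j) \to -\infty$ as $r \to \infty$, and for large $r$ the leading term of $z_j$ in $\cD_{\theta_r}$ is a unit of $k[\eps^{\pm 1}]$ times
\[ \sum_i (\gr p)^{-i} P_{j,i}(\xi)^{p^r}. \]
\end{lemma}

\begin{proof}
We have $p^{s_0}\partial_i = \log(1 + b_i)$. For $v_{\theta_r}$ exactly two terms of this series dominate, namely $b_i^{p^r}/p^r$ and $b_i^{p^{r+1}}/p^{r+1}$, and their valuation is $1/(p-1) - r$. So for large $r$ only the terms of top degree in $z_j$ contribute. They give a unit times $P_j(\xi^{p^r} + (\gr p)^{-1}\xi^{p^{r+1}})$.
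\end{proof}

A function on $K$ is \emph{polynomial of degree $\le \nu$} if it is a linear combination of matrix coefficients of irreducible algebraic representations with $|\lambda| \le \nu$.

\begin{lemma}\label{lemma:schwarz}
For each $\theta$ there are $\theta'$ and $c, C > 0$ such that, if $\mu \in \cD(K)$ kills the polynomial functions of degree $\le \nu$, then $v_\theta(\mu) \ge v_{\theta'}(\mu) + c\nu - C$. In particular, a distribution killing all polynomial functions is zero.
\end{lemma}

\begin{proof}
Projecting the matrix $p^{-s_0}(g - 1)$ linearly onto $\g(\Z_p)$ gives an analytic isomorphism $x : K \to \Z_p^n$ whose coordinates are polynomial functions. So the topology of $\cD(K)$ is also defined by the norms $w_\rho(\mu) = \min_\alpha \bigl(v_p(\mu\binom{x}{\alpha}) + \rho|\alpha|\bigr)$, for $\rho > 0$. Choose $\rho$ with $v_\theta \ge w_\rho - O(1)$, and then $\theta'$ with $w_{\rho/2} \ge v_{\theta'} - O(1)$. Our $\mu$ kills $\binom{x}{\alpha}$ for $|\alpha| \le c'\nu$, so $w_\rho(\mu) \ge w_{\rho/2}(\mu) + c'\nu\rho/2$.
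\end{proof}

We shall need to compare leading terms in characteristics $p$ and $0$. Let $S = \Lambda[[Y_1, \dots, Y_a]]$. Let $M$ be a right $S$-module, flat over $\OO$, with generators $m_1, \dots, m_h$, and put $\Mb = M/\varpi M$. All filtrations on these modules will be the ones generated by the $m_i$ in degree 0.

For $w \in \Q_{>0}^a$ we filter $\Omega[[Y]]$ by $\deg b_i = 1$ and $\deg Y_i = w_i$, and obtain a $k[Y, \xi]$-module $\gr_w \Mb$. We may also filter it lexicographically, first by degree in $Y$ and then by degree in $b$. The resulting module $\gr_{\mathrm{lex}} \Mb$ has $\gr(\Mb/\sum \Mb Y_i)$ as a quotient. Finally, for $\rho \in \Q_{>0}^a$ let $S_{\theta, \rho}$ be the completion of $\cD_\theta[Y]$ for the valuation with $v(Y_i) = \rho_i$, and let $M_{\theta, \rho} = M \otimes_S S_{\theta, \rho}$.

\begin{lemma}\label{lemma:lifting}{~}
\begin{enumerate}
\item For each $w$ and all small $\theta$, we have $\gr M_{\theta, \theta w} = (\gr_w \Mb)[\eps^{\pm 1}]$.
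\item There is a $\rho$ such that, for all small $\theta$, we have $\gr M_{\theta, \rho} = (\gr_{\mathrm{lex}} \Mb)[\eps^{\pm 1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\Omega[[Y]]$ is compact, and for either filtration its graded ring is Noetherian. So by choosing standard bases we obtain an exact sequence $\overline{F}_2 \to \overline{F}_1 \to \overline{F}_0 \to \Mb \to 0$, with the $\overline{F}_i$ filtered free of finite rank, whose graded sequence is exact. As $M$ is flat over $\OO$, this lifts to an exact sequence $F_2 \to F_1 \to F_0 \to M \to 0$ over $S$.

Only finitely many matrix entries occur here. In case (1), if $\theta$ is small, terms divisible by $\varpi$ do not affect their leading parts. In case (2) the same holds if the $\rho_i$ have a common value which is small compared with $v_p(\varpi)$, and $\theta$ is small compared with this value. So the graded complex of $F_\bullet \otimes_S S_{\theta, \rho}$ is $(\gr \overline{F}_\bullet)[\eps^{\pm 1}]$, which is exact at $F_1$. By completeness the map from $F_1 \otimes S_{\theta, \rho}$ to $F_0 \otimes S_{\theta, \rho}$ is strict, and so its cokernel commutes with $\gr$.
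\end{proof}

\subsection{Slopes and symbols}
\label{ssect:slopes}

Let $\DD$ be the completion of the skew field of fractions of $\Omega$ for the $\m$-adic valuation $v$, and let $\DD^\circ$ be its valuation ring. The ring $\gr \DD$ is commutative: it is obtained from $k[\xi]$ by inverting the non-zero homogeneous elements.

Let $V$ be a right $\DD$-vector space of dimension $h$. We write norms on $V$ additively, and require them to have rational values. Every norm has an orthogonal basis, any two norms differ by a bounded function, and $\gr V$ is free of rank $h$ over $\gr \DD$. An automorphism $t$ of $V$ is \emph{pure of slope $s$} if $v(t^j x) - v(x) - js$ is bounded for $j \in \Z$ and $x \ne 0$.

\begin{lemma}\label{lemma:slopes}{~}
\begin{enumerate}
\item An endomorphism $t$ of $V$ determines a canonical decomposition $V = V_\infty \oplus \bigoplus_{s \in \Q} V_s$, with $t$ nilpotent on $V_\infty$ and pure of slope $s$ on $V_s$.
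\item Let $t_1, \dots, t_a$ be commuting automorphisms, with joint decomposition $V = \bigoplus_{s \in \Q^a} V_s$. Let $v$ be any norm with $v(t_i x) \ge v(x)$ for all $i$ and $x$. Then there is a norm $v'$ for which the $V_s$ are orthogonal and $v'(t_i x) = v'(x) + s_i$ on $V_s$. Moreover $|v - v'|$ is bounded in terms of $h$ and the slopes alone.
\end{enumerate}
\end{lemma}

We say that a norm such as $v'$ is \emph{adapted} to $t_1, \dots, t_a$.

\begin{proof}
By Fitting's lemma we may assume $t$ invertible. Let $V_s$ be the set of $x$ for which $v(t^j x) - js$ is bounded below as $j$ runs over $\Z$. These are subspaces, stable under the commutant of $t$. The map $t$ is pure of slope $s$ on $V_s$, and so their sum is direct.

Regard $V$ as a right $\DD[Y]$-module. If $x$ is killed by a monic polynomial of degree $r$ whose Newton polygon has the single slope $s$, then
\begin{equation}\label{eq:companion}
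v(t^j x) - js \ge \min_{0 \le i < r} \bigl(v(t^i x) - is\bigr) \qquad (j \in \Z).
\end{equation}
Let $f$ be the minimal polynomial of an arbitrary $x$, and $s$ a slope of $f$. The non-commutative Hensel lemma \cite[\S 2.2]{kedlaya} gives $f = f' f_s$, where $f_s$ has only the slope $s$ and $f'$ does not have this slope. By \eqref{eq:companion}, $x f'$ generates a submodule of $V_s$, whose dimension is $\deg f_s$. Counting dimensions, we get $x \in \bigoplus V_s$. This proves (1), and shows that the minimal polynomial of any $x \in V_s$ has only the slope $s$.

For (2), consider first a single $t$. By \eqref{eq:companion} we have $|v(t^j x) - v(x) - js| \le hs$ for non-zero $x \in V_s$. Given $x = \sum x_s$, there is therefore a bounded $j \ge 0$ for which the non-zero $t^j x_s$ have distinct norms. Hence
\[ v(x) \le v(t^j x) = \min_s v(t^j x_s) \le \min_s v(x_s) + O(1), \]
with a constant depending only on $h$ and the slopes. Applying these two bounds to each $t_i$ in turn, we see that $v'(x) = \min_s \min_{\alpha \in \Z^a} \bigl(v(t^\alpha x_s) - \alpha \cdot s\bigr)$ has the required properties.
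\end{proof}

For an adapted norm, the $t_i$ induce commuting $\gr \DD$-linear automorphisms $\gr t_i$ of each $\gr V_s$.

\begin{definition}
A \emph{symbol} of $t = (t_1, \dots, t_a)$ is a system of simultaneous eigenvalues $\eta = (\eta_1, \dots, \eta_a)$ of the $\gr t_i$ on some $\gr V_s$, in an algebraic closure of $k(\xi)$.
\end{definition}

Regard $\gr V_s$ as a graded $k[Y, \xi]$-module, with $Y_i$ of degree $s_i$ acting as $\gr t_i$. The ideals of the points $(\eta, \xi)$ are exactly the minimal primes of its annihilator; in particular they are homogeneous.

The symbols do not depend on the adapted norm. Indeed, if a homogeneous $g$ kills $\gr V_s$, then a lift of $g$ to $\Omega[Y]$ raises the norm by at least $\deg g + c$ for some $c > 0$. So a power of $g$ kills the graded module for any other adapted norm. It follows that the symbols are also unchanged when we extend scalars to a finite extension of $k$, or to the skew field attached to a larger group.

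\subsection{Operators with small fibre}

\begin{proposition}\label{prop:independent}
Let $y_1, \dots, y_a$ be commuting topologically nilpotent endomorphisms of the right module $\Mb = \Omega^h$, such that $\Mb/\sum y_i \Mb$ has dimension at most $u$. Then there are $t_1, \dots, t_d$ in the maximal ideal of $R = k[[y_1, \dots, y_a]]$ which are invertible on $\Mb \otimes_\Omega \DD$, and all of whose symbols have coordinates algebraically independent over $k$.
\end{proposition}

\begin{proof}
Write $\Mb \otimes \DD$ as a direct sum of indecomposable $(R, \DD)$-bimodules, and let $V$ be one of them. By lemma \ref{lemma:slopes}, each $f \in R$ is either nilpotent on $V$ or pure of some slope $s(f) \ge 0$. The elements of the first kind form a prime ideal $\p$, and $V' = V/\p V$ is non-zero. Using adapted norms on $V'$, we see that $s$ is a valuation on $R/\p$, positive on the maximal ideal. Let $\gr_s R$ be its graded ring.

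We first show that $\gr_s R$ has transcendence degree at least $d$ over $k$. The argument is modelled on the proof of Abhyankar's inequality. By Nakayama's lemma, $\Mb/\Mb\m^{\nu+1}$ is generated over $R$ by $O(\nu^u)$ elements. Fix $\nu$ so large that this is less than the number of monomials of degree $\le \nu$ in $u + 1$ variables. Let $m_i$ be a basis vector of $\Mb$, and let $I \subseteq \{1, \dots, n\}$ have $u + 1$ elements. Express the $m_i b^\alpha$, for $\alpha$ supported in $I$ and $|\alpha| \le \nu$, in terms of these generators. Linear algebra over the domain $R/\p$ gives a relation
\[ \sum_\alpha f_\alpha (m_i b^\alpha - r_\alpha) = 0 \quad \text{in } V', \qquad r_\alpha \in \Mb\m^{\nu+1}, \]
with the $f_\alpha \in R$ not all in $\p$.

Choose a norm on $V'$ adapted to the family $f$ of all the $f_\alpha \notin \p$, for all $i$ and $I$. Then choose $i$ such that $v(m_i)$ is minimal. The leading term of $m_i b^\alpha - r_\alpha$ is $(\gr m_i)\xi^\alpha$, so for each $I$ a non-empty sum $\sum (\gr f_\alpha) \xi^\alpha$ kills $\gr m_i$. Let $\eta$ be a symbol of $f$ in the support of $\gr m_i$. Its coordinates are non-zero, so any $u + 1$ of the $\xi_j$ are algebraically dependent over $k(\eta)$. Thus $k(\eta)$ has transcendence degree at least $n - u = d$. A homogeneous relation in $\gr_s R$ between the members of $f$ acts nilpotently on $\gr V'$, and so is satisfied by $\eta$. The claim follows.

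Now let $V_l$, $\p_l$, $s_l$ run over all the summands. For each $l$ choose $f_{l,1}, \dots, f_{l,d}$ in the maximal ideal of $R$ whose leading terms in $\gr_{s_l} R$ are algebraically independent. No $\p_l$ is maximal. So by prime avoidance, after adding elements of a high power of the maximal ideal, we may assume that none of the $f_{l,i}$ lies in any of these primes. Choose a valuation $w_l$ on $\gr_{s_l} R$, trivial on $k$, for which the leading terms of $f_{l,1}, \dots, f_{l,d}$ have linearly independent values. Put
\[ t_i = \prod_l f_{l,i}^{N_l}. \]
For positive integers $(N_l)$ outside a proper algebraic subset, the leading terms of $t_1, \dots, t_d$ have linearly independent values under every $w_l$. They are then algebraically independent in every $\gr_{s_l} R$.

Finally, give $V_l$ a norm adapted to $t$, and let $\Phi \in k[Y]$ be non-zero and homogeneous of degree $r$ for the weights $s_l(t_i)$. Then $\Phi(t)$ raises the norm by at least $r$. It is also pure of slope $r$, so its Dieudonn\'e determinant has valuation $r \dim V_l$. Hence $\Phi(\gr t)$ is invertible, and $\Phi$ vanishes at no symbol of $t$ on $V_l$. The ideal of a symbol is homogeneous, so the result follows.
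\end{proof}

\section{Classical and $p$-adic automorphic forms}
\label{sect:global}

We return to the groups $G \supset H$ of the introduction. A lattice in $W$, together with $e$, gives integral models of both. Fix a large prime $p$ which splits completely in $F'$, such that $G$ and $H$ are split and reductive over $\Z_p$ and $\langle e, e\rangle$ is a unit at $p$. Fix also an isomorphism $\iota : \overline{\Q}_p \to \C$. Until \S\ref{ssect:zero}, $A$ denotes either group, and $\g$, $K$, $\Lambda$, $n$, $d$, $u$ are the objects attached to $A_{\Z_p}$ in \S\ref{sect:local}.

\subsection{Polynomial forms}
\label{ssect:polynomial}

Let $U^p \subset A(\A_f^p)$ be compact open, and let
\[ \mathcal{Y} = A(\Q) \backslash A(\A_f) / U^p. \]
The group $K$ acts on $\mathcal{Y}$ with finitely many orbits. It acts freely, since stabilisers are finite and $A(\Q)$ has no $p$-torsion for large $p$. So the $\OO$-valued measures on $\mathcal{Y}$ form a free right $\Lambda$-module $M$ of finite rank $h$. This is the dual of the completed cohomology group considered in \cite[\S 3.10]{loeffler}.

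Let $\TT \subset \End_\Lambda M$ be the closed $\OO$-subalgebra generated by the spherical Hecke operators outside a finite set of primes. It is compact, and is a finite product of local rings. We take $E$ large enough that they all have residue field $k$.

Let $\cP(\nu)$ be the space of functions $\phi : \mathcal{Y} \to \overline{\Q}_p$ such that, for each $g \in A(\A_f)$, the function $\gamma \mapsto \phi(g\gamma)$ on $K$ is a polynomial $\phi_g$ of degree $\le \nu$. The formula
\[ \phi^\C(g, g_\infty) = (\iota\phi_g)\bigl(\iota(g_p)^{-1} g_\infty\bigr) \]
identifies $\cP(\nu)$ with the space of automorphic forms of level $U^p K$ whose weights satisfy $|\lambda| \le \nu$; compare \cite[\S 8]{gross} and \cite[\S 3.8]{loeffler}. This respects the Hecke operators and the algebraic action of $A$ by right translation.

In particular $\TT$ and $Z(\g)$ act by scalars on each isotypic part of $\cP(\nu)$. The number of automorphic representations of weight $\lambda$ which occur is at most $h \dim V_\lambda$, where $V_\lambda$ is the representation of highest weight $\lambda$. So the number of systems of eigenvalues in $\cP(\nu)$ is $O(\nu^d)$.

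\subsection{Results from the literature}
\label{ssect:inputs}

\begin{definition}
A pair of automorphic representations of $G$ and $H$ is \emph{distinguished} if $\int_{H(\Q) \backslash H(\A)} \phi\, \phi'$ is non-zero for some automorphic forms $\phi$ and $\phi'$ in their isotypic components.
\end{definition}

We shall use three known results.

\smallskip
\noindent (a) There is a finite union of hyperplanes in the space of weights with the following property. If the weight $\lambda$ of $\pi$ lies outside it, in which case we call $\pi$ \emph{very regular}, then $\pi$ has a generic Arthur parameter, and there is a continuous $\rho_\pi : \operatorname{Gal}(\overline{\Q}/F') \to \GL_r(\overline{\Q}_p)$ attached to it. At a set of places of density one, the trace of Frobenius is the eigenvalue on $\pi$ of a $p$-integral Hecke operator independent of $\pi$. The Hodge--Tate weights at the places above $p$ are fixed affine functions of $\lambda$, whose linear parts span the dual of the space of weights. For the parameters see \cite{arthur, chen-zou, ishimoto, kmsw, mok}. For the Galois representations see \cite{chenevier-harris} and \cite{guerberoff} in the unitary case, and \cite{shin} in general.

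\smallskip
\noindent (b) The universal deformation ring of a continuous $k$-valued pseudocharacter of $\operatorname{Gal}(\overline{\Q}_p/\Q_p)$ is Noetherian \cite{chenevier}. The coefficients of the Sen polynomial are rigid analytic functions on its generic fibre \cite[prop.~1.1]{paskunas-quast}.

\smallskip
\noindent (c) If $\pi$ and $\pi'$ have generic Arthur parameters and form a distinguished pair, then $L(\frac12, \pi \times \pi') \ne 0$. This direction of the Gan--Gross--Prasad conjecture is proved for both types of group in \cite[\S 5]{jiang-zhang}; see also \cite[\S 1.1.5]{bpcz}.

\subsection{The fibre of the Hecke algebra}

\begin{proposition}\label{prop:fibre}
There are topologically nilpotent $y_1, \dots, y_a \in \TT$ such that $\Mb/\sum y_i \Mb$ has dimension at most $u$.
\end{proposition}

\begin{proof}
We first note that an endomorphism of $M \otimes_\Lambda \cD(K)$ whose transpose kills all very regular polynomial forms is zero. Indeed, some non-zero $z_0 \in Z(\g)$ kills the remaining polynomial forms. The product of our endomorphism with $z_0$ is zero by lemma \ref{lemma:schwarz}, and $\cD(K)$ is a domain.

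In particular the very regular systems of eigenvalues embed the compact ring $\TT$ as a closed subring of a product of copies of $\overline{\Q}_p$. By (a) and Chebotarev's theorem, the traces of the $\rho_\pi$ come from a continuous $\TT$-valued pseudocharacter.

It suffices to treat each local factor of $\TT$, and the corresponding summand of $M$, separately; we keep the notation $\TT$ and $M$. Let $y_1, \dots, y_a \in \TT$ be the images of generators of the maximal ideals of the deformation rings in (b), for all the places above $p$. The coefficients of the Sen polynomials of $\rho_\pi$ are then the values at $y(\pi)$ of fixed power series which converge on the open unit polydisc. By (a), every polynomial in $\lambda$ is integral over the ring generated by these coefficients. So there are such power series $a_i$ for which
\begin{equation}\label{eq:integral}
z_j^N + a_{N-1}(y) z_j^{N-1} + \dots + a_0(y) = 0
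\end{equation}
on the very regular forms. The series $a_i(y)$ converge on $M \otimes \cD(K)$, because a power of each $y_l$ has entries in the maximal ideal of $\Lambda$. By the first paragraph, \eqref{eq:integral} holds on $M \otimes \cD(K)$.

Let $Y_i$ act on $M$ as $y_i$, and take $\rho$ as in lemma \ref{lemma:lifting}(2). By continuity, the central element $z_j^N + \sum a_i(Y) z_j^i$ kills $M_{\theta_r, \rho}$. The valuations of the $a_i(Y)$ depend on $\rho$ but not on $r$, whereas $v_{\theta_r}(z_j) \to -\infty$. So for large $r$ the element $(\gr z_j)^N$ kills $(\gr_{\mathrm{lex}} \Mb)[\eps^{\pm 1}]$. Comparing powers of $\eps$ in lemma \ref{lemma:casimir}, we see that every $P_{j,i}$ vanishes on the support of $\gr_{\mathrm{lex}} \Mb$, and hence on that of $\gr(\Mb/\sum y_i \Mb)$. Now apply proposition \ref{prop:nilcone}.
\end{proof}

\subsection{Symbols of Hecke operators}

\begin{theorem}\label{thm:symbols}
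There are $t_1, \dots, t_d \in \TT$, invertible on $\Mb \otimes_\Omega \DD$, such that for each of their symbols $\eta$ all the twisted invariants $P_{j,i}(\xi)$ are algebraic over $k(\eta)$.
\end{theorem}

\begin{proof}
Apply proposition \ref{prop:independent} to the $y_i$ of proposition \ref{prop:fibre}, and lift the result to topologically nilpotent elements $t_1, \dots, t_d \in \TT$. Let $Y_i$ act on $M$ as $t_i$. Let $\eta$ be a symbol, arising from the summand $V_s$ of $\Mb \otimes \DD$, and let $\q \subset k[Y, \xi]$ be the ideal of $(\eta, \xi)$. The slopes $s_i$ are positive, and we may use them as weights.

We claim that $\q$ lies in the support of $\gr_s \Mb$. Let $g$ be a homogeneous element killing $\gr_s \Mb$, and let $x \in \Mb$. The characteristic variety of $x\,\Omega[[Y]]$ is contained in that of $\Mb$. So some power of $g$ is the leading term of an element killing $x$, and this power kills the leading term of the image of $x$ in $V_s$. Such leading terms span $\gr V_s$ over $\gr \DD$, since the fractions $x a^{-1}$ with $a \in \Omega$ are dense in $\Mb \otimes \DD$. Hence $g \in \q$, proving the claim.

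There is thus a basis vector $m_1$ of $M$ whose class in $\gr_s \Mb$ has annihilator contained in $\q$. Suppose that some $P_{j,i}(\xi)$ is transcendental over $k(\eta)$. Fix $\theta = \theta_r$, with $r$ so large that lemmas \ref{lemma:casimir} and \ref{lemma:lifting}(1) apply. A Laurent polynomial in $\eps$ is algebraic over $k(\eta, \eps)$ only if all its coefficients are algebraic over $k(\eta)$. So $\eta_1, \dots, \eta_d$ and $\gr z_j$ are algebraically independent over $k(\eps)$.

Let $\Phi \in \OO[Y_1, \dots, Y_d, Z]$ have degree $D$ and a unit coefficient. By this independence, there is no cancellation between the leading terms of the monomials in $\Phi(Y, z_j) \in S_{\theta, \theta s}$, and $\gr \Phi(Y, z_j) \notin \q[\eps^{\pm 1}]$. By lemma \ref{lemma:lifting}(1), the element $m_1 \Phi(Y, z_j)$ of $M_{\theta, \theta s}$ therefore has valuation at most $C_1 D$. It is the image of $\mu = \Phi(t, z_j) m_1 \in \cD(K)^h$, so
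\begin{equation}\label{eq:lower}
v_\theta(\mu) \le C_1 D.
\end{equation}

On the other hand, $t_1, \dots, t_d$ and $z_j$ act semisimply on $\cP(\nu)$ with $O(\nu^d)$ systems of eigenvalues, so they generate an $E$-algebra of dimension $O(\nu^d)$. Hence we can choose $\Phi$ of degree $D = O(\nu^{d/(d+1)})$ such that $\Phi(t, z_j)$ kills $\cP(\nu)$. Then $\mu$ kills $\cP(\nu)$, and lemma \ref{lemma:schwarz} gives
\[ v_\theta(\mu) \ge v_{\theta'}(\mu) + c\nu - C \ge c\nu - C_2 D - C. \]
For large $\nu$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{A zero estimate}
\label{ssect:zero}

We now use both groups, with arbitrary tame levels and with $K_H = K_G \cap H(\Q_p)$. From here on $\Lambda$, $\Omega$, $\DD$ and $n$ refer to $G$. Let $h$ and $h'$ be the ranks of $M_G$ and $M_H$, and let $t$ and $t'$ be the families of $d_G$ and $d_H$ Hecke operators given by theorem \ref{thm:symbols}.

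We make $M_H$ into a left module by inversion in $K_H$. This replaces $\xi$ by $-\xi$ and does not affect theorem \ref{thm:symbols}. Choosing base points for the orbits in $\mathcal{Y}_G$ and $\mathcal{Y}_H$, we have
\[ M_G \otimes_{\OO[[K_H]]} M_H = \Mat_{h \times h'}(\Lambda). \]
This module is dual to the continuous functions on $\mathcal{Y}_G \times \mathcal{Y}_H$ which are invariant under the diagonal action of $K_H$. The $t_i$ act on it by left multiplication, and the $t'_i$ by right multiplication. For a polynomial $\Phi$ in $d_G + d_H = n$ variables, we write $J \mapsto \Phi \cdot J$ for the action of $\Phi(t, t')$.

In the next proposition we allow $k$ to be replaced by any finite extension. The constant does not depend on this extension.

\begin{proposition}\label{prop:zero}
There is a constant $C$ with the following property. Let $\Phi$ be a non-zero polynomial over $k$ of degree $\le D$, and let $J_1, \dots, J_r \in \Mat_{h \times h'}(\Omega)$. Let $Q$ be a module killed by $\m^\nu$, and suppose that one of the following holds.
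\begin{enumerate}
\item $Q$ is the quotient of $\Omega^{h \times 1}$ by a right submodule which is stable under $t$ and contains the columns of all the $\Phi \cdot J_i$; and the columns of the $J_i$ generate $\Omega^{h \times 1}$.
\item $Q$ is the quotient of $\Omega^{1 \times h'}$ by a left submodule which is stable under $t'$ and contains the rows of all the $\Phi \cdot J_i$; and the rows of the $J_i$ generate $\Omega^{1 \times h'}$.
\end{enumerate}
Then $\dim_k Q \le C (D + 1) \nu^{n-1}$.
\end{proposition}

\begin{proof}
Put $V = \DD^{h \times 1}$ and $V' = \DD^{1 \times h'}$. Give them any norms adapted to $t$ and $t'$, and give $V \otimes_\DD V' = \Mat_{h \times h'}(\DD)$ the tensor product norm. It is the orthogonal sum of the spaces $V_s \otimes V'_{s'}$, whose graded modules are $\gr V_s \otimes_{\gr \DD} \gr V'_{s'}$.

The simultaneous eigenvalues of $(\gr t, \gr t')$ on such a module are pairs $(\eta, \eta')$ of symbols. By theorem \ref{thm:symbols} and proposition \ref{prop:separation}, the $\xi_i$ are all algebraic over $k(\eta, \eta')$. So the $n$ coordinates of $(\eta, \eta')$ are algebraically independent. The part of $\Phi$ of lowest degree for the weights $(s, s')$ therefore acts invertibly on the graded module. It follows that
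\begin{equation}\label{eq:izumi}
v(\Phi \cdot J) \le v(J) + \kappa \qquad \text{for all } J \in V \otimes V',
\end{equation}
for an integer $\kappa = O(D + 1)$. By the uniformity in lemma \ref{lemma:slopes}(2), after increasing $\kappa$ by a constant, \eqref{eq:izumi} holds for \emph{all} norms on $V$ and $V'$ whose unit balls are lattices stable under $t$ and $t'$ and whose values are integers.

The two cases are symmetrical, so we treat (1). Let $\mathcal{L} = (\DD^\circ)^{h \times 1}$. Let $\mathcal{V} \subseteq \mathcal{L}$ be the $\DD^\circ$-span of the vectors $t^\alpha x$, where $\alpha \ge 0$ and $x$ is a column of some $\Phi \cdot J_i$. The element $b_1$ is a uniformiser of $\DD$. Apply \eqref{eq:izumi} to the standard norm on $V'$ and the norm on $V$ with unit ball $\mathcal{V} + \mathcal{L} b_1^{\kappa+1}$. We have $v(\Phi \cdot J_i) \ge 0$, so $v(J_i) \ge -\kappa$. As the columns of the $J_i$ span $\mathcal{L}$, this means that $\mathcal{L} b_1^\kappa \subseteq \mathcal{V} + \mathcal{L} b_1^{\kappa+1}$. By Nakayama's lemma, $\mathcal{L} b_1^\kappa \subseteq \mathcal{V}$.

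Choose a basis of $\mathcal{V}$ from among the $t^\alpha x$, and let $B \in \Mat_{h \times h}(\Omega)$ have these vectors as its columns. The entries of $B^{-1}$ have valuation at least $-\kappa$. So the kernel of $B$ on $(\Omega/\m^\nu)^h$ is contained in $(\m^{\nu - \kappa}/\m^\nu)^h$, which has dimension at most $h \kappa \nu^{n-1}$. (If $\kappa > \nu$ we read $\m^{\nu-\kappa}$ as $\Omega$.) The cokernel has the same dimension as the kernel, and $Q$ is a quotient of it.
\end{proof}

\subsection{Non-vanishing of periods}

For $\cS \subseteq \cR_A(U, X)$, let $\cF(\cS)$ be the space of $U$-invariant automorphic forms in the sum of the isotypic components of the members of $\cS$.

\begin{theorem}\label{thm:periods}
Let $\{A, A'\} = \{G, H\}$ and let $U \subset A(\A_f)$ be compact open. There are a compact open $U' \subset A'(\A_f)$ and a constant $C$ such that, for all $X \ge 1$ and all $\cS \subseteq \cR_A(U, X)$,
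\[ \dim \cF(\cS) \le C\, (1 + N)^{1/n_G} X^{n_A - 1}, \]
where $N$ is the number of distinguished pairs in $\cS \times \cR_{A'}(U', CX)$.
\end{theorem}

\begin{proof}
We may assume that $U = U_A^p K_A$, since shrinking $U$ only enlarges $\cF(\cS)$. We shall take $U' = U_{A'}^p K_{A'}$ for a tame level chosen below. We regard $\cF = \cF(\cS)$ as a subspace of $\cP_A(X)$; it is stable under $K_A$ and $\TT_A$.

There is a non-zero polynomial $\Phi$ in $n$ variables, of degree $D = O(N^{1/n})$, which vanishes at the eigenvalues of $(t, t')$ on all $N$ distinguished pairs. Decomposing into isotypic components, we obtain:
\begin{itemize}
\item[($*$)] if $\Psi \in \cF \otimes \cP_{A'}(CX)$, then $\Phi(t, t')\Psi$ and all its translates under $G(\A_f)$ have period zero over $H$.
\end{itemize}
If $\Psi$ is invariant under $K_H$, the corresponding complex form is invariant under $H(\R)$. By the formula of \S\ref{ssect:polynomial}, its period is then a non-zero constant times $\iota \sum_a \Psi(y_a, y_a)$, where $y_1 = 1, y_2, \dots, y_{h'}$ represent the $K_H$-orbits in $\mathcal{Y}_H$.

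Extend $E$ so that $\Phi$ and $\cF$ are defined over it, and scale $\Phi$ to be integral with non-zero reduction. Let $\cF^\circ$ be the lattice of $\OO$-valued functions in $\cF$, and $\overline{\cF}$ its reduction. Then $\overline{\cF}{}^\vee$ is a quotient of $\Mb_A$, of dimension $\dim \cF$.

Take the basis $\partial_i$ for $A$ to consist of root vectors and derivatives of cocharacters. Each $\exp(p^{s_0}\partial_i)$ is then killed on $\cF$ by a monic polynomial of degree $O(X)$ whose roots are all congruent to 1. So there is an integer $j$ with $X \le p^j = O(X)$ such that each $b_i^{p^j}$ kills $\overline{\cF}$; that is, $K_A^{p^j}$ acts trivially on $\overline{\cF}$. Put $\nu = n p^j$, so that $\m^\nu$ kills $k[K_G/K_G^{p^j}]$.

\smallskip
\emph{The case $A = G$.} By weak approximation, the $K_G$-orbits in $\mathcal{Y}_G$ have representatives $g_1, \dots, g_h \in G(\A_f^p)$. Choose $U_H^p$ contained in every $g_i U_G^p g_i^{-1}$. Let $J_i$ be the matrix of the functional $\Psi \mapsto \sum_a \Psi(y_a g_i, y_a)$. Its first column is the Dirac measure at $g_i$, so the columns of the $J_i$ generate $M_G$.

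Given any $\phi_1, \dots, \phi_{h'} \in \cF$, the formula $\Psi(\,\cdot\,, y_a\gamma) = \gamma^{-1}\phi_a$, for $\gamma \in K_H$, defines a $K_H$-invariant element of $\cF \otimes \cP_H(CX)$. So ($*$) shows that every column of $\Phi \cdot J_i$ kills $\cF$. Applying proposition \ref{prop:zero}(1) to $Q = \overline{\cF}{}^\vee$ gives $\dim \cF = O((D + 1) X^{n_G - 1})$, as required.

\smallskip
\emph{The case $A = H$.} Shrinking $U_H^p$, we may assume that $U_H^p = U_G^p \cap H(\A_f^p)$ for some $U_G^p$. Then $\mathcal{Y}_H \to \mathcal{Y}_G$ is injective, as one sees from the components at $p$. If $s_0$ is large, distinct $K_H$-orbits in $\mathcal{Y}_H$ lie in distinct $K_G$-orbits in $\mathcal{Y}_G$. We make these choices at the outset, and include the $y_a$ among the base points of $\mathcal{Y}_G$. The period functional then has matrix $J = \left(\begin{smallmatrix} 1 \\ 0 \end{smallmatrix}\right)$, with an identity block of size $h'$, and the rows of $J$ generate $\Lambda^{1 \times h'}$.

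We regard $K_H$-invariant elements of $\cP_G(CX) \otimes \cF$ as maps $\psi : \mathcal{Y}_G \to \cF$ with $\psi(y\gamma) = \gamma^{-1}\psi(y)$ for $\gamma \in K_H$. We claim that, for suitable $C$, every $K_G^{p^j}$-invariant map $\overline{\psi} : \mathcal{Y}_G \to \overline{\cF}$ with this equivariance is the reduction of such a $\psi$ with values in $\cF^\circ$. It suffices to prove this on one orbit, which we identify with $K_G$.

For a vector $x$ of the same length as $e$, the map
\[ r_x(z) = z - \frac{\langle z, e + x\rangle}{\langle e, e + x\rangle}(e + x) \]
is an isometry sending $e$ to $-x$. So $\tau(x) = r_x r_e \in G$ sends $e$ to $x$, and $\tau(e) = 1$. Put $\chi(g) = \tau(ge)^{-1} g$. This is a rational map from $G$ to $H$ with $\chi(g\gamma) = \chi(g)\gamma$ for $\gamma \in H$. Its denominator $\Delta(g) = N_{F'/\Q}\langle e, e + ge\rangle$ is right $H$-invariant and congruent to a fixed unit on $K_G$, and $\chi(K_G) \subseteq K_H$.

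For $\phi \in \cF^\circ$ and a suitable $l = O(X)$, the map $g \mapsto \Delta(g)^l \chi(g)^{-1}\phi$ is therefore equivariant, polynomial of degree $O(X)$, and $\cF^\circ$-valued on $K_G$. Now
\[ \overline{\psi}(g) = \chi(g)^{-1}\, \overline{\psi}(\tau(ge)), \]
and $\overline{\psi}(\tau(ge))$ depends only on the coordinates $x_i$ of $p^{-s_0}(ge - e)$ modulo $p^j$. Any $k$-valued function of these residues is the reduction of an $\OO$-linear combination of the products $\prod \binom{x_i}{\alpha_i}$ with $\alpha_i < p^j$. These products are right $H$-invariant polynomials of degree $O(X)$. This proves the claim.

The space of maps $\overline{\psi}$ on one orbit is dual to
\[ Q = k[K_G/K_G^{p^j}] \otimes_{k[K_H/K_H^{p^j}]} \overline{\cF}{}^\vee, \]
which is the quotient of $\Omega^{1 \times h'}$ by a left submodule stable under $t'$. By the claim and ($*$), the rows of $\Phi \cdot J$ vanish in $Q$. So proposition \ref{prop:zero}(2) gives
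\[ p^{j(n_G - n_H)} \dim \cF = \dim Q = O\bigl((D + 1) X^{n_G - 1}\bigr). \]
Since $p^j \ge X$, this completes the proof.
\end{proof}

\section{Central values}

\subsection{Proofs of the main results}
\label{ssect:proofs}

We saw in \S\ref{ssect:polynomial} that $\#\cR_A(U, X) = O(X^{d_A})$. Conversely, let $\cS$ be the whole of $\cR_A(U, X)$. Then $\cF(\cS)$ contains the polynomial functions of degree $\le X$ on $\Gamma \backslash A(\R)$, for some finite group $\Gamma$, and so has dimension $\gg X^{n_A}$. Theorem \ref{thm:periods} gives $N \gg X^{d_G + d_H}$ for large $X$. Hence $\#\cR_A(U, X) \gg X^{d_A}$, as stated in the introduction.

\begin{proof}[Proof of theorem \ref{thm:main}]
There are $O(\dim V_\lambda)$ representations of level $U$ and weight $\lambda$. So for any $\beta > 0$, the number of $\pi \in \cR_A(U, X)$ with $\dim \pi_\infty \le \beta X^{n_A - d_A}$ is $O(\beta X^{d_A})$. If $\beta$ is a small multiple of $\delta$, these make up at most half of $\cS$. Hence $\dim \cF(\cS) \gg \delta^2 X^{n_A}$.

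Theorem \ref{thm:periods} now gives $1 + N \gg \delta^{2n_G} X^{n_G}$. The number of pairs in which one member is not very regular is $O(X^{n_G - 1})$. By the lower bound on $\delta$, this is at most $N/2$ if $C$ is large. The remaining distinguished pairs satisfy $\pi \sim \pi'$, by (a) and (c).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:individual}]
Suppose there are more than $\delta X^{d_A}$ exceptions, and let $\cS$ consist of $\lceil \delta X^{d_A} \rceil$ of them. There are then fewer than $2c\, \delta^{2n_G} X^{n_G}$ pairs $\pi \sim \pi'$ with $\pi \in \cS$. If $c$ is less than half the constant of theorem \ref{thm:main}, this is a contradiction.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:chains}]
Choose $U_1$ arbitrarily, and let $U_{i+1}$ be the level attached to $U_i$ by theorem \ref{thm:main}. Write $d_i$ for $d_{G_i}$. Suppose inductively that there are $\gg X^{d_1 + \dots + d_i}$ chains $\pi_1 \sim \dots \sim \pi_i$ with weights $O(X)$. Each $\pi_i$ is the last term of $O(X^{d_1 + \dots + d_{i-1}})$ of them. So if $\delta$ is a small enough constant, at most half of the chains end in an exception to corollary \ref{cor:individual}. Each of the others extends in $\gg X^{d_{i+1}}$ ways. This completes the induction, and it remains to replace $X$ by a small multiple of itself.
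\end{proof}

\begin{remark}
The argument allows an arbitrary set of representations of one group, but it needs all the representations of the other. This is what supplies the $K_H$-invariant test functions in the proof of theorem \ref{thm:periods}, and it is why the functionals that kill them form a module over a full matrix ring. We have no substitute for an arbitrary set of \emph{pairs}, which is what a proof of density one would require.
\end{remark}

\end{document}
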